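\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}

\title{The power alternative for automorphisms of free products and of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any two outer automorphisms of a residually finite hyperbolic group have powers which commute or generate a free group. This follows from a combination theorem for free products. Its proof replaces North-South dynamics by a bound on cancellation which holds for every automorphism, whatever its growth. For free groups, we also obtain an analogue of Thurston's construction of pseudo-Anosov maps under optimal hypotheses, and we show that Koberda's theorem on high powers of mapping classes has no analogue.
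\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group. In this paper we study the subgroups of $\Out(G)$ generated by high powers of given elements. A group satisfies the \emph{power alternative} if, for any two of its elements $g,h$, there is $N\geq1$ such that $g^N$ and $h^N$ commute or freely generate a free group. Unlike the Tits alternative, this property fails in $\mathrm{GL}_3(\ZZ)$. It holds in right-angled Artin groups by Baudisch~\cite{Bau} and in mapping class groups by McCarthy~\cite{McC}. Wise asked about it for nonpositively curved groups, and Hagen, Martin and Sartori~\cite{HMS} proved it for further classes, including free-by-cyclic groups.

For automorphism groups, the usual source of free subgroups is North-South dynamics. Guerch~\cite{Gue1} proved that every exponentially growing $\phi\in\Out(F_n)$ has such dynamics on the space of currents relative to its polynomial subgroups. He used this in~\cite{Gue2} to detect the exponential growth of a subgroup by a single element. For an arbitrary pair of automorphisms there are two difficulties. The two elements act on different spaces of currents, and a failure to commute may be visible only in their polynomial parts, which these spaces discard. In $\Out(F_n)$, high powers were shown to generate a free group for independent fully irreducible elements~\cite{BFH,KL} and for exponentially growing elements satisfying further independence conditions~\cite{Tay,Gho}. Bering~\cite{Ber} treated pairs of linear growth and recorded the general case as open.

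We work in the more general setting of free products. Our main application is the following.

\begin{theo}\label{T1}
Let $G$ be a residually finite hyperbolic group. Then $\Out(G)$ and $\Aut(G)$ satisfy the power alternative.
\end{theo}

If $G$ is moreover nonelementary, any extension $1\to G\to\Gamma\to Q\to1$ maps to $\Aut(G)\times Q$ with finite kernel. Hence $\Gamma$ satisfies the power alternative whenever $Q$ does.

Say that a group has \emph{bounded periods} if each of its automorphisms $\Phi$ has a positive power which fixes every $\Phi$-periodic element. Torsion-free hyperbolic groups have bounded periods~\cite{Sho,GL}. So do finitely generated linear groups in characteristic zero. Indeed, they are virtually residually $p$ for two primes $p$, and for each of them all periods of a suitable power of $\Phi$ are powers of $p$. The next theorem is a counterpart of Horbez's combination theorem for the Tits alternative~\cite{Hor1}. We write $\Aut(G,\cF)$ and $\Out(G,\cF)$ for the subgroups fixing each conjugacy class in $\cF=\{[A_1],\ldots,[A_p]\}$.

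\begin{theo}\label{T2}
Let $G=A_1*\cdots*A_p*F_r$ be finitely generated, torsion-free and residually finite, with bounded periods. If $\Out(A_i)$ and $A_i\rtimes\Aut(A_i)$ satisfy the power alternative for every $i$, then so do $\Out(G,\cF)$ and $\Aut(G,\cF)$.
\end{theo}

For free groups, our methods also describe the elements of the free subgroup. Thurston~\cite{Thu} obtained pseudo-Anosov maps as products of two twists which together fill a surface. Clay and Pettet~\cite{CP} and G\"ultepe~\cite{Gul} found analogues for sufficiently independent Dehn twists of $F_n$, and Ghosh~\cite{Gho} for certain exponentially growing pairs. The following version makes no assumption on the type of the generators, and its hypotheses are necessary.

\begin{theo}\label{T3}
Let $n\geq3$ and let $\phi,\psi\in\Out(F_n)$ have no commuting positive powers. Suppose that no conjugacy class of a nontrivial element or of a nontrivial proper free factor is periodic under both. Then, for all large $N$, the elements $\phi^N,\psi^N$ freely generate a free group, in which every element not conjugate to a power of a generator is fully irreducible and atoroidal.
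\end{theo}

In mapping class groups, the power alternative is explained by a theorem of Koberda~\cite{Kob}: suitable powers of any finitely many elements generate a subgroup of a right-angled Artin group. No such explanation is available here.

\begin{theo}\label{T4}
There are six elements of $\Aut(F_3)$, hence of $\Out(F_n)$ for every $n\geq4$, whose $N$-th powers generate, for every $N\geq1$, a group which embeds in no right-angled Artin group.
\end{theo}

The exponent in Theorems~\ref{T1} and~\ref{T2} depends on the pair, and we do not know whether it can be chosen uniformly. Residual finiteness enters the argument in Lemma~\ref{Lcross} and in Case~2 of Proposition~\ref{Preturn}, and we do not know how to remove it.

We now outline the proof of Theorem~\ref{T2}. Section~\ref{S3} concerns one automorphism $\phi$. We show that long segments in its iterates contain \emph{windows} of finitely many $\phi$-periodic types (Proposition~\ref{Pwindows}). We also show that a long window of a nonperiodic type is never cancelled by a power of $\phi$, whatever surrounds it (Proposition~\ref{Pstable}). In Section~\ref{S4} we play ping-pong with these windows, relative to a maximal free factor system which is periodic under $\phi$ and $\psi$. A high power of $\psi$ need not stretch a window of $\phi$, since it may only create large angles at the vertices of a Grushko tree. We prove that either a new window appears within three syllables, or the pair already generates a free group in its action on a subquotient with three free factors. This leaves the case where $\phi$ and $\psi$ preserve a tree, which is handled by induction in Section~\ref{S5}, following the scheme of~\cite{Hor1}. Theorems~\ref{T3} and~\ref{T4} are proved in Section~\ref{S6}.

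\section{Preliminaries}

\subsection{Grushko trees, angles and minimal lines}

Until the end of Section~\ref{S4}, the group $G=A_1*\cdots*A_p*F_r$ is finitely generated, torsion-free and residually finite, with bounded periods. The set $\cF=\{[A_1],\ldots,[A_p]\}$ is a \emph{free factor system}, and $p+r$ is the \emph{Kurosh rank}. An element is \emph{peripheral} if it is conjugate into some $A_i$. We write $\cF\leq\cF'$ if each $A_i$ is conjugate into a group of the free factor system $\cF'$. If $\cF'$ is \emph{proper}, that is, different from $\{[G]\}$, each of its groups inherits from $\cF$ a free factor system of smaller Kurosh rank. Elements conjugate into such a group are \emph{simple}.

A \emph{Grushko tree} $S$ is a cocompact simplicial $G$-tree with at least one edge and trivial edge stabilizers, whose nontrivial vertex stabilizers are the conjugates of the $A_i$. We fix the midpoint $x_0$ of an edge. Let $V$ be the set of vertices with nontrivial stabilizer, and let $\partial(G,\cF)=V\cup\partial_\infty S$. This set is compact for the \emph{observers' topology}, which is generated by the components of complements of points (see~\cite{CHL,GH1}). An \emph{arc} is the $G$-orbit of an ordered pair $(u,w)$ of distinct elements of $V$, and its length is $d(u,w)$. The length of a conjugacy class is its translation length in $S$.

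Choose, equivariantly in $v\in V$, a proper $G_v$-invariant metric on the set of edges at $v$. The \emph{angle} at $v$ between two points $X,Y\neq v$ is the distance between the edges pointing to them. It is positive exactly when $v$ lies between $X$ and $Y$. There are finitely many orbits of segments of bounded length with bounded angles. By \emph{bounded cancellation} we mean the following standard facts: changing the Grushko tree, or applying an element of $\Aut(G,\cF)$, induces a quasi-isometry and a homeomorphism of $\partial(G,\cF)$, and takes bounded families of angles to bounded families.

A \emph{line} is an oriented bi-infinite geodesic of $S$. A line $\lambda$ is \emph{minimal} if each of its finite oriented segments has a translate in all its sufficiently long segments. Two minimal lines are \emph{equivalent} if they have the same finite segments up to translation. For this it is enough that their translates share arbitrarily long segments. The group $\Out(G,\cF)$ acts on equivalence classes, and we call $\lambda$ \emph{$\phi$-periodic} if its class is. A \emph{return} of a segment $\sigma\subseteq\lambda$ is an element $\gamma\neq1$ such that $\sigma$ and $\gamma\sigma$ lie, with their orientations, in one translate of $\lambda$. The axis of $\gamma$ then contains $\sigma$.

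A sequence of nonzero integers is \emph{divisible} if every positive integer divides all but finitely many of its terms.

\subsection{Limit trees}\label{Slimit}

Let $\phi\in\Out(G,\cF)$, and let $E=G\rtimes\ZZ$ be its mapping torus. The image of $h\in E$ in $\ZZ$ is its \emph{height}. We write $h(g)=hgh^{-1}$, so that the elements of height $m$ induce the representatives of $\phi^m$. The group $E$ acts on $\partial(G,\cF)$.

We need some additional endpoints for geodesics. Let $\Theta\in E$ have height $1$. A coset $g\langle\Theta\rangle$ with $g\in G$ is a \emph{flow point}, located at $gx_0$. The group $E$ acts on flow points by left multiplication. Thus an element $h$ of height $m$ takes this point to one located at $hg\Theta^{-m}x_0$. We denote by $P$ the union of $\partial(G,\cF)$ and of the flow points of finitely many elements $\Theta$. Geodesics, angles and convergence for points of $P$ refer to their locations.

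Suppose that the Kurosh rank is at least $2$. Let $\cF'\geq\cF$ be a maximal proper $\phi$-periodic free factor system, and replace $\phi$ by a power lying in $\Out(G,\cF')$. Choose $S$ so that a Grushko tree $S'$ for $\cF'$ is obtained by collapsing disjoint subtrees $S_v$ to vertices $v$. The remaining edges are the \emph{top edges}, and we take $x_0$ in one of them. There are two cases.

If $\cF'$ is \emph{sporadic}, we take for $S'$ the associated one-edge free splitting. Then $E$ acts on $S'$ by isometries. After passing to a power, each edge is fixed by a unique element of height $1$.

Otherwise $\phi$ is fully irreducible relative to $\cF'$. It then has a train track representative~\cite{FM}, and the following holds.

\begin{theo}\label{Ttrees}
There are two $\RR$-trees $T_+$ and $T_-$ on which $E$ acts by homotheties and $G$ by isometries. Elements of positive height dilate $T_+$ and contract $T_-$. Moreover:

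\noindent$(1)$ The $G$-stabilizers of nondegenerate segments are trivial, and there are finitely many $G$-orbits of directions at branch points. The nontrivial point stabilizers are the vertex groups of $S'$ and possibly the conjugates of one cyclic group $\langle c\rangle$, where $c$ is hyperbolic in $S'$ and has a $\phi$-periodic conjugacy class.

\noindent$(2)$ There are $G$-equivariant Lipschitz maps $j_\pm\colon S'\to T_\pm$, $E$-equivariant maps $Q_\pm\colon\partial(G,\cF')\to\overline T_\pm\cup\partial_\infty T_\pm$, and a constant $B$, such that $j_\pm([X,Y])$ is within Hausdorff distance $B$ of $[Q_\pm X,Q_\pm Y]$.

\noindent$(3)$ Call $[X,Y]$ a \emph{leaf} of $T_\pm$ if $X\neq Y$ and $Q_\pm X=Q_\pm Y$. The only common leaves of $T_+$ and $T_-$ are the axes of the conjugates of $c$.

\noindent$(4)$ If $T$ is a very small $(G,\cF')$-tree not homothetic to $T_-$, then $T\phi^m$ converges projectively to $T_+$.
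\end{theo}

The trees and Assertion~$(4)$ are due to Levitt and Lustig~\cite{LL} for free groups and to Francaviglia, Martino and Syrigos~\cite{FMS} in general. The trees are arational~\cite{GH2}, so $(1)$ follows from~\cite{Hor1,Hor2}. For $(2)$, see~\cite{LL,GH1}. If there is no element $c$, Assertion~$(3)$ follows from the unique duality theorem of~\cite{GH1}. Otherwise the trees are dual to the transverse laminations of a pseudo-Anosov map of a surface having $c$ as a boundary curve~\cite{Hor1}, and $(3)$ is classical.

We extend $Q_\pm$ equivariantly to $P$ by sending $\langle\Theta\rangle$ to the fixed point of $\Theta$ in the completion $\overline T_\pm$. Assertion~$(2)$ remains true with a larger $B$.

\begin{lem}\label{LQ}
Let $Q$ be $Q_+$ or $Q_-$.

\noindent$(1)$ If $X_k\to X$ and $Y_k\to Y$ in the observers' topology of $S'$, then every compact subsegment of the open segment $(QX,QY)$ lies in $[QX_k,QY_k]$ for large $k$.

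\noindent$(2)$ If the distance between $[QX_k,QX'_k]$ and $[QY_k,QY'_k]$ tends to infinity, then so does the distance between $[X_k,X'_k]$ and $[Y_k,Y'_k]$.
\end{lem}

\begin{proof}
Assertion~$(2)$ follows from Theorem~\ref{Ttrees}~$(2)$. So does $(1)$, up to an error $2B$, since $[X_k,Y_k]$ eventually contains any finite part of $[X,Y]$. To make the error arbitrarily small, first apply an element of $E$ with a large dilation factor.
\end{proof}

\section{Long segments in the iterates of an automorphism}\label{S3}

In this section we fix $\phi\in\Out(G,\cF)$. By bounded cancellation, the statements below are insensitive to the choice of $S$ and $x_0$, and it suffices to prove them for a power of $\phi$. We use this freely. All inductions are on the Kurosh rank, with the notation of Section~\ref{Slimit}.

\subsection{Drift at a vertex}

A subset of $G$ is a \emph{drift set} if its elements are products of a bounded number of powers of elements of a fixed finite subset of $E-G$. After passing to a power of $\phi$, this finite subset can be taken to consist of elements of height $1$. The identity
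$$\Psi^{i}\Theta^{j-i}\Psi^{-j}=(\Psi^{i}\Theta^{-i})(\Theta^{j}\Psi^{-j})$$
then shows that a drift set lies in a finite product of sets of the form $\{\Theta^m\Theta'^{-m}\mid m\in\ZZ\}$. The growth of such products is studied in~\cite{CHHL}, where they are called palangres.

Let $v$ be a vertex of $S'$ with stabilizers $A\neq1$ in $G$ and $E_v$ in $E$. Then $E_v$ is the mapping torus of $\phi|_A$. Let $P_v$ be the set of points of $P$ whose location in $S'$ is not $v$. For $X\in P_v$, let $e(X)$ be the edge of $S'$ at $v$ pointing to $X$. Fix representatives of the $A$-orbits of edges at $v$, and let $\pi(X)\in A$ be the element taking one of them to $e(X)$.

\begin{lem}\label{Ldrift}
After replacing $\phi$ by a power, the following hold.

\noindent$(1)$ If $\Psi\in E_v$ has height $1$, the elements $\pi(X)^{-1}\,\Psi^{-m}(\pi(\Psi^mX))$, for $X\in P_v$ and $m\in\ZZ$, form a drift set of $A$.

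\noindent$(2)$ If $X\in P_v$ is a vertex or a flow point, there is $\Theta\in E_v$ of positive height such that $\{e(\Theta^mX)\mid m\geq0\}$ is finite.
\end{lem}

\begin{proof}
Given a finite set $\cE$ of edges at $v$, say that $X$ \emph{follows $\Theta$ forwards} (resp.\ \emph{backwards}) if $e(\Theta^mX)\in\cE$ for all $m\geq0$ (resp.\ $m\leq0$).

\medskip\noindent{\bf Claim.} For a suitable $\cE$, there are finitely many elements of $E_v$ of positive height such that every $X$ with $\pi(X)=1$ follows one of them forwards or backwards.
\medskip

We prove $(2)$ along with the claim. Suppose first that $\cF'$ is sporadic. A point $X\in\partial(G,\cF)$ follows the element fixing $e(X)$. Let $X=g\langle\Theta_1\rangle$ be a flow point and put $\Theta_2=g\Theta_1g^{-1}$. Choose $y\in S'$, depending only on $\Theta_1$, which is fixed by $\Theta_1$ or is the midpoint of an edge of its axis. If $gy=v$, then $\Theta_2\in E_v$ fixes $X$, and only finitely many such $X$ satisfy $\pi(X)=1$. Otherwise, for $h\in E_v$ of height $m$, the edge $e(hX)$ makes a uniformly bounded angle with $h\,e(\Theta_2^{-m}gy)$. The sequence $e(\Theta_2^{-m}gy)$, $m\in\ZZ$, changes at most once. Hence $X$ follows the element fixing $e(gy)$ forwards or backwards. The element fixing the eventual value of the sequence satisfies $(2)$.

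Suppose now that $\cF'$ is not sporadic. Assume that $Q_+X\neq Q_+v$. Some $\Theta\in E_v$ of positive height fixes the direction at $Q_+v$ containing $Q_+X$. So there is $y$ in the open segment $(Q_+v,Q_+X)$ which lies between $Q_+v$ and $\Theta y$. By Lemma~\ref{LQ}~$(1)$, the point $Q_+X'$ lies beyond $y$ for all $X'$ in a neighborhood $W$ of $X$. Choose $m_0$ with $d(Q_+v,\Theta^{m_0}y)>B$. All the points $\Theta^mX'$ with $m\geq m_0$ and $X'\in W$ are mapped beyond $\Theta^{m_0}y$. By Theorem~\ref{Ttrees}~$(2)$, no geodesic between two of them contains $v$. Using bounded cancellation for $m<m_0$, we see that all of $W$ follows $\Theta$ forwards, for a suitable $\cE$. Similarly, if $Q_-X\neq Q_-v$, a neighborhood of $X$ follows some element backwards.

The first possibility covers all vertices. By Theorem~\ref{Ttrees}~$(3)$, each end is covered by one of the two. If a flow point $g\langle\Theta_1\rangle$ is mapped to $Q_+v$, it is fixed by $g\Theta_1g^{-1}\in E_v$. This proves $(2)$. By compactness, finitely many of the neighborhoods $W$ cover all of $\pi^{-1}(1)$ except finitely many flow points. This proves the claim.

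\medskip
Pass to a power so that the elements in the claim have height $1$. Let $X\in P_v$ and $m\geq0$, and put $\Xi_i=\pi(\Psi^iX)^{-1}\Psi^i$, so that $\pi(\Xi_iX)=1$. Let $t$ be the least $i\in[0,m]$ such that $\Xi_iX$ follows one of these elements forwards, or $t=m$ if there is none. If $t>0$, then $\Xi_{t-1}X$ follows one of them backwards. Hence
$$\Xi_m=s_3\Theta'^{\,m-t}\,\Xi_t,\qquad \Xi_t=s_2\Psi\,\Xi_{t-1},\qquad \Xi_{t-1}=\Theta^{t-1}s_1\,\Xi_0,$$
where $\Theta,\Theta'$ and $s_1,s_2,s_3\in A$ range over finite sets, and the last two equalities are omitted if $t=0$. Thus $\Xi_m\Xi_0^{-1}$ is a product of boundedly many powers of elements of a fixed finite subset of $E_v-A$. Replacing $X$ by $\Psi^mX$ gives the same conclusion for $m<0$. The element in $(1)$ equals $\Xi_0\Xi_m^{-1}\Psi^m$, so $(1)$ follows.
\end{proof}

\begin{lem}\label{Ldirection}
Let $w\in V$, and let $X\neq w$ be an element of $V$ or a flow point. There is $\Theta\in E$ of positive height fixing $w$ such that the edges of $S$ at $w$ pointing to the $\Theta^mX$, $m\geq0$, form a finite set.
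\end{lem}

\begin{proof}
In Kurosh rank $1$, the point $X$ is a flow point and we take the element of height $1$ fixing it. In general, let $S_v$ contain $w$. If $X\in S_v$, we apply the induction hypothesis to $A=G_v$. Otherwise let $\Theta'$ be given by Lemma~\ref{Ldrift}~$(2)$. We may assume that it has height $1$. For $h\in E_v$ of height $m\geq0$, we have $e(hX)\in h\Theta'^{-m}\cE$ with $\cE$ finite. So the angle at $w$ between $hX$ and the flow point $h\langle\Theta'\rangle$ of $A$ is bounded. We apply the induction hypothesis to $\langle\Theta'\rangle$.
\end{proof}

\subsection{The forest of periodic arcs}

Two elements of $E-G$ are \emph{commensurable} if they have a common nonzero power. Let $\Gamma_\phi$ be the bipartite graph whose vertices are the elements of $V$ and the commensurability classes $[\Theta]$, where $v$ is joined to $[\Theta]$ if a nonzero power of $\Theta$ fixes $v$. The group $E$ acts on $\Gamma_\phi$. An arc $(u,w)$ is $\phi$-periodic exactly when $u$ and $w$ have a common neighbor.

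Let $y_0,[\Theta_1],y_1,\ldots,[\Theta_s],y_s$ be a reduced path in $\Gamma_\phi$. Choose the $\Theta_i$ of the same positive height and fixing their neighbors in the path. Then
\begin{equation}\label{Erot}
\Theta_1^m\,y_i=g_1(m)\cdots g_{i-1}(m)\,y_i,\qquad\text{where } g_i(m)=\Theta_i^m\Theta_{i+1}^{-m}\in G_{y_i}.
\end{equation}
So the image of $(y_{i-1},y_i,y_{i+1})$ is a translate of $(y_{i-1},y_i,g_i(m)y_{i+1})$. The map $m\mapsto g_i(m)$ is injective because $[\Theta_i]\neq[\Theta_{i+1}]$. Hence the angle of this triple tends to infinity with $|m|$, and for large $|m|$ the points $\Theta_1^my_i$ lie in order on a geodesic. In particular $y_0\neq y_s$, and \emph{$\Gamma_\phi$ is a forest}. Note also that $g_i(m)$ tends to $1$ in the profinite topology of $G_{y_i}$ along any divisible sequence. Indeed, for a finite characteristic quotient $R$ of $G_{y_i}$, the element $(g_i(1),\Theta_{i+1})$ has finite order in $R\rtimes\Aut(R)$.

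\begin{lem}\label{Lbounded}
\noindent$(1)$ Let $\Theta,\Theta'$ have the same nonzero height. Then $d(x_0,\Theta^m\Theta'^{-m}x_0)$ is bounded if $[\Theta]$ and $[\Theta']$ are in the same component of $\Gamma_\phi$, and tends to infinity with $|m|$ otherwise.

\noindent$(2)$ The lengths of the images under $\phi^m$ of an arc $(u,w)$ (resp.\ of a nonperipheral class $[\gamma]$) are bounded if $u$ and $w$ are in the same component (resp.\ if $\gamma$ preserves a component), and tend to infinity with $|m|$ otherwise.
\end{lem}

We call the arc or the class \emph{$\phi$-bounded} or \emph{$\phi$-unbounded} accordingly.

\begin{proof}
$(1)$ In the first case, along the multiples of some integer, $\Theta^m\Theta'^{-m}$ is a product of the elements $g_i$, which move $x_0$ a bounded amount. Conversely, suppose that the distance is bounded along a sequence $m\to+\infty$, the case $m\to-\infty$ being symmetric. We argue by induction, and rank $1$ is clear.

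If $\cF'$ is not sporadic, then $\Theta$ and $\Theta'$ must have the same fixed point in $\overline T_+$. If its stabilizer is a vertex group of $S'$, we conclude by induction. Otherwise the stabilizer is trivial or conjugate to $\langle c\rangle$. Then $\Theta^2$ and $\Theta'^2$ centralize it, and boundedness forces $\Theta^2=\Theta'^2$.

Let $\cF'$ be sporadic. If one of the two elements is hyperbolic in $S'$, then both are, with the same repelling end and translation length. Then $\Theta^{-1}\Theta'\in G$ fixes a ray, so $\Theta=\Theta'$. Otherwise let $\Theta_1,\ldots,\Theta_{s-1}$ be the elements of the same height fixing the successive edges of the path from $\Fix(\Theta)$ to $\Fix(\Theta')$. Put $\Theta_0=\Theta$ and $\Theta_s=\Theta'$. The elements $\Theta_i^m\Theta_{i+1}^{-m}$ lie in the successive vertex groups of this path. Up to a bounded error, the displacement of their product in $S$ is the sum of their displacements. We apply the induction hypothesis to each of them.

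$(2)$ For arcs, apply $(1)$ to elements fixing $u$ and $w$. Suppose that $\gamma$ preserves a component. If it is elliptic there, it fixes a class $[\Theta]$, so $[\gamma]$ is $\phi$-periodic. If it is hyperbolic, then~\eqref{Erot}, applied along its axis, shows that the lengths are bounded. Conversely, suppose that the lengths are bounded along a sequence $m\to+\infty$. If $\gamma$ is elliptic in $S'$, we use induction. Otherwise, if $\cF'$ is not sporadic, then $\gamma$ is elliptic in $T_+$, so it is conjugate to a power of $c$ and fixes a class $[\Theta]$. If $\cF'$ is sporadic, let $\Theta$ fix an edge of the axis of $\gamma$ in $S'$. This edge lies on the axis of $\Theta^m(\gamma)=\Theta^m(\gamma\Theta\gamma^{-1})^{-m}\gamma$. By $(1)$, the classes $[\Theta]$ and $\gamma[\Theta]$ are in the same component.
\end{proof}

A sequence of arcs or of conjugacy classes is \emph{broken} if their geodesics (taken cyclically for classes) are concatenations of a fixed finite list of arcs, the \emph{pieces}, with angles tending to infinity at the junctions. Let $\alpha$ be an arc or a nonperipheral class which is $\phi$-bounded but not $\phi$-periodic. Its \emph{$\phi$-path} is the path joining its endpoints in $\Gamma_\phi$, or the axis of a representative in an invariant component. Along a divisible sequence, $\phi^m(\alpha)$ is broken by~\eqref{Erot}. Its pieces, called the \emph{$\phi$-pieces} of $\alpha$, are the periodic arcs joining consecutive elements of $V$ on the $\phi$-path. The same formula shows that an element with $\phi$-periodic class is elliptic in every component that it preserves.

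\begin{lem}\label{Lexpand}
Let $(\alpha_k)$ be a broken sequence with a $\phi$-unbounded piece. If $|m_k|\to\infty$, the length of $\phi^{m_k}(\alpha_k)$ tends to infinity.
\end{lem}

\begin{proof}
We may assume that $m_k>0$. A junction has the form $(u,v,\theta_kw)$, with $u,v,w$ fixed and $\theta_k\to\infty$ in $G_v$. Apply Lemma~\ref{Ldirection} at $v$ to $u$ and to $w$. After passing to a power of $\phi$, we get elements $\Theta_u,\Theta_w$ of height $1$. If the image of the junction under $\phi^m$ has angle zero, then $b_m=\Theta_u^m\theta_k\Theta_w^{-m}$ lies in a finite set $Z\subseteq G_v$ independent of $k$ and $m$.

Let $J$ be larger than the sum of the numbers $|Z|$ over all junctions. If the sequence $(b_m)$ takes a value twice, it is periodic. If its period is at most $J$, then for large $k$ it avoids $Z$, since each of $b_0,\ldots,b_J$ tends to infinity with $k$. Otherwise any $J$ consecutive terms are distinct. So for large $k$ there is $m\in[m_k,m_k+J]$ such that no junction has an image of angle zero under $\phi^m$. The length of $\phi^m(\alpha_k)$ is then the sum of the lengths of the images of the pieces, which tends to infinity. Bounded cancellation concludes the proof.
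\end{proof}

\subsection{Windows}

\begin{lem}\label{Lleaves}
Suppose that $\cF'$ is not sporadic. The minimal lines of $S$ which cross a top edge and are leaves of $T_+$ or $T_-$ form finitely many equivalence classes. In particular, they are $\phi$-periodic.
\end{lem}

\begin{proof}
We treat $T_+$ and discard the axes of conjugates of $c$. Choose $R$ larger than the overlap of any two distinct such axes in $S'$. Consider the leaves of $T_+$ with a marked edge, taken in a fixed set of orbit representatives, which is not the middle of a segment of length $2R+1$ shared with one of these axes. They form a compact set $\mathcal K$ by Lemma~\ref{LQ}~$(1)$. It contains no leaf of $T_-$, and each line under consideration has a translate in it. By the same lemma, $\mathcal K$ is covered by finitely many open sets, say $q$, in each of which the $Q_-$-images share a nondegenerate oriented segment.

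Take $q+1$ of our lines. For each $m\geq0$, the $\phi^m$-images of two of them have translates in the same open set. Apply an element of height $-m$. By Lemma~\ref{LQ}~$(2)$, translates of the two original lines share a segment whose length tends to infinity with $m$. Some pair occurs for infinitely many $m$, and these two lines are equivalent.
\end{proof}

\begin{defi}
A \emph{type} for $\phi$ is one of the following.

\noindent(E) A $\phi$-periodic minimal line which is not the axis of an element, and such that all returns of its sufficiently long segments are $\phi$-unbounded.

\noindent(A) The axis of an element whose conjugacy class is $\phi$-periodic.

\noindent(C) A periodic sequence $(\alpha_i)_{i\in\ZZ/s\ZZ}$ of $\phi$-periodic arcs.

For any periodic sequence of arcs $(\alpha_i)_{i\in\ZZ/s\ZZ}$, a \emph{chain} of length $L$ is a sequence of vertices $y_i\in V$, indexed by $L+1$ consecutive integers, such that $(y_i,y_{i+1})\in\alpha_i$ and the triples $(y_{i-1},y_i,y_{i+1})$ with congruent indices modulo $s$ lie in distinct $G$-orbits.

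A \emph{window of size $L$} of type (E) or (A) is a translate of a segment of the line of length at least $L$. One of type (C) is a segment passing in order through a chain of length at least $L$, with angle at least $L$ at each vertex of the chain.
\end{defi}

\begin{prop}\label{Pwindows}
For every drift set $\mathcal D$ there is a finite list of types with the following property. Let $\sigma_k\subseteq[x_0,g_kx_0]$ be segments whose lengths tend to infinity, with $g_k\in\mathcal D$. Then, along a subsequence, they contain windows of one type in the list, with sizes tending to infinity.
\end{prop}

\begin{proof}
We argue by induction, and rank $1$ is clear. Passing to subsegments and subsequences, we may assume that $g_k=\Theta^{m_k}\Theta'^{-m_k}$, with $\Theta,\Theta'$ fixed of height $1$. By symmetry, we may assume that $m_k\to+\infty$. The geodesic $[x_0,g_kx_0]$ joins the images under $\Theta^{m_k}$ of the flow points $\langle\Theta\rangle$ and $\langle\Theta'\rangle$, which have the same location.

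\medskip\noindent{\bf Case 1.} The segments $\sigma_k$ contain arbitrarily long subsegments without top edges.

After translation, these lie in a fixed $S_v$, and the geodesic is $[\Psi^{m_k}X_k,\Psi^{m_k}Y_k]$, with $\Psi\in E_v$ of height $1$ and $\pi(X_k)=\pi(Y_k)$. By Lemma~\ref{Ldrift}~$(1)$ with $m=-m_k$, the elements $\pi(\Psi^{m_k}X_k)^{-1}\pi(\Psi^{m_k}Y_k)$ lie in a drift set of $G_v$ which does not depend on the sequence. The intersection of the geodesic with $S_v$ is determined by this element up to translation and a bounded error. We conclude by induction.

\medskip
From now on, top edges occur in $\sigma_k$ with bounded gaps.

\medskip\noindent{\bf Case 2.} The system $\cF'$ is sporadic.

In $S'$, the geodesic lies in $[x_0,\Theta^{m_k}x_0]\cup g_k[\Theta'^{m_k}x_0,x_0]$. Up to orientation and translation, and after passing to subsegments, we may therefore assume that $\Theta$ is hyperbolic in $S'$ and that $\sigma_k$ lies in the ray $\rho\subseteq S$ above a positive half of its axis. We may also assume that $\sigma_k$ goes to infinity in $\rho$.

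Let $e_1,\ldots,e_{s+1}=\Theta e_1$ be consecutive edges of this axis, and let $\Theta_j$ be the element of height $1$ fixing $e_j$. The pair $(\Theta^ie_j,\Theta^ie_{j+1})$ is a translate of $(e_j,\Theta_j^i\Theta_{j+1}^{-i}e_{j+1})$. Its distance in $S$ is bounded along a sequence $i\to\infty$. By Lemma~\ref{Lbounded}, all the $[\Theta_j]$ lie in one component of $\Gamma_\phi$, which is therefore $\Theta$-invariant.

Suppose that $\Theta$ is hyperbolic in this component, and let $(y_l)_{l\in\ZZ}$ be the elements of $V$ on its axis. The arcs $(y_l,y_{l+1})$ are $\phi$-periodic, so they form a periodic sequence. By~\eqref{Erot}, the angles of consecutive triples tend to infinity as $l\to+\infty$. Triples whose indices are congruent modulo a suitable period are distinct iterates of one triple, so they lie in distinct $G$-orbits. By Lemma~\ref{Lbounded}, the distance in $S$ from $\Theta^ie_1$ to $\Theta^iy_0$ is bounded. Hence $\rho$ passes through $y_l$ for all large $l$, and we obtain windows of type (C).

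Otherwise $\Theta$ fixes a class $[\Theta'']$ in this component, as it fixes no element of $V$. We can then write $\Theta^q=a\Theta''$, where $\Theta''$ has height $q$ and commutes with $a\in G$. By Lemma~\ref{Lbounded}, the distance in $S$ from $\Theta^{qi}e_1$ to $a^ie_1$ is bounded. So $\rho$ eventually coincides with the axis of $a$, which is of type (A).

\medskip\noindent{\bf Case 3.} The system $\cF'$ is not sporadic.

The distance between the $Q_-$-images of the two endpoints tends to $0$. We claim that for every $R$ there is $R'$ such that, for large $k$, every subsegment of $\sigma_k$ of length $R'$ contains one of length $R$ with angles at most $R'$. Otherwise, after translating and passing to a subsequence, $\sigma_k$ would have angles tending to infinity at two fixed vertices $u,w$ separated by a top edge. The endpoints would converge to $u$ and $w$. As $Q_-u\neq Q_-w$, this contradicts Lemma~\ref{LQ}~$(1)$.

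Pass to a subsequence along which each orbit of oriented segments occurs in $\sigma_k$ either for all large $k$ or for no large $k$. Let $\mathcal L$ be the set of those which occur. Consider the subsets of $\mathcal L$ which are closed under taking subsegments and contain arbitrarily long segments. By the claim, $\mathcal L$ is one of them, and for each $R$ all of them meet a fixed finite set of segments of length $R$. By Zorn's lemma there is a minimal one, $\mathcal L_0$. Each segment in $\mathcal L_0$ occurs in all sufficiently long ones, since those avoiding it form a smaller subset. So $\mathcal L_0$ is the set of segments of a minimal line $\lambda$, and $\sigma_k$ contains longer and longer segments of $\lambda$.

The line $\lambda$ is a leaf of $T_-$ by Lemma~\ref{LQ}~$(1)$, so Lemma~\ref{Lleaves} leaves finitely many possibilities for its class. If it is an axis, it is that of a conjugate of $c$, of type (A). Otherwise the returns of its long segments are hyperbolic in $T_+$ by Theorem~\ref{Ttrees}~$(1)$, and it is of type (E).
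\end{proof}

\begin{coro}\label{Ccreate}
There is a finite list $\cW(\phi)$ of types, in which every axis is that of a simple element, with the following property. Let $\alpha_k$ be arcs or conjugacy classes of bounded length, and suppose that the length of $\phi^{m_k}(\alpha_k)$ tends to infinity. Then, along a subsequence, the geodesic of $\phi^{m_k}(\alpha_k)$ (any period of it, for a class) contains windows of one type in $\cW(\phi)$, with sizes tending to infinity.
\end{coro}

\begin{proof}
Choose $\Phi\in E$ of height $1$, and $\Theta_i$ of height $1$ normalizing $A_i$. The elements $(\Phi^m\Theta_i^{-m})^{\pm1}$ and $\Phi^m(g)^{\pm1}$, for $g$ in a basis of $F_r$, form a drift set $\mathcal D$. Each $\alpha_k$ is represented by a product of boundedly many basis elements and elements of the $A_i$. So, apart from a part of bounded length, $\phi^{m_k}(\alpha_k)$ is covered by boundedly many translates of segments $[x_0,gx_0]$ with $g\in\mathcal D$. Proposition~\ref{Pwindows} thus applies to any of its long subsegments.

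It remains to avoid axes of nonsimple elements. If there are arbitrarily long subsegments without top edges, we use these. Otherwise the lengths in $S'$ tend to infinity, so $\cF'$ is not sporadic. For a train track representative of $\phi^{\pm1}$, the image of $\alpha_k$ consists of boundedly many legal segments, and we use a long one. We are in Case~3, where the only possible axis is that of $c$. But a legal segment cannot contain two periods of $c$, since $c$ does not grow.
\end{proof}

\subsection{Stable segments}

A sequence of segments $\sigma_k$ whose lengths tend to infinity is \emph{admissible} for $\phi$ if one of the following holds.

\noindent$(a)$ They are translates of segments of one minimal line which is not $\phi$-periodic.

\noindent$(b)$ There are a finite set of arcs which are not $\phi$-periodic, an integer $q$ and a sequence $D_k\to\infty$ such that every subsegment of $\sigma_k$ of length $q$ contains one of these arcs, with angles of $\sigma_k$ at least $D_k$ at both its endpoints.

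Subsegments whose lengths tend to infinity are again admissible.

\begin{lem}\label{Lincompatible}
Translates of segments $[x_0,g_kx_0]$, with $g_k$ in a drift set, do not contain an admissible sequence.
\end{lem}

\begin{proof}
By Proposition~\ref{Pwindows}, it suffices to show that windows of one type with sizes tending to infinity are not admissible. In $(b)$ and in type (C), angles tending to infinity occur with bounded gaps. This is impossible in a minimal line, where every fixed segment recurs with bounded gaps. So $(a)$ excludes (C), and $(b)$ excludes (E) and (A). Condition~$(a)$ excludes (E) and (A) because the two minimal lines would be equivalent. Finally, in a window of type (C) of large size, an arc from a fixed finite set with large angles at both ends must join consecutive vertices of the chain. It is then periodic, which contradicts $(b)$.
\end{proof}

\begin{prop}\label{Pstable}
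Let $(\sigma_k)$ be admissible. Let $[X_k,Y_k]$ and $[X'_k,Y'_k]$ be geodesics with endpoints in $P$ which contain $\sigma_k$ with its orientation. For any $h_k\in E$, the distance between $[h_kX_k,h_kX'_k]$ and $[h_kY_k,h_kY'_k]$ tends to infinity.
\end{prop}

\begin{proof}
We argue by induction. In rank $1$ there is no admissible sequence. It is enough to prove the conclusion along a subsequence. Let $m_k$ be the height of $h_k$. By bounded cancellation and symmetry, we may assume that $m_k\to+\infty$.

By Lemma~\ref{Lincompatible}, moving an endpoint along a translate of $[x_0,gx_0]$, with $g$ in a drift set, removes only a bounded part of $\sigma_k$ from the geodesic. For $\Psi$ of height $1$, the flow points $g\langle\Theta\rangle$ and $g\Theta^{-m_k}\Psi^{m_k}\langle\Psi\rangle$ differ in this way, and their $h_k$-images have the same location. So we may assume that all flow points belong to an element of our choice.

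Suppose that the $\sigma_k$ contain arbitrarily long subsegments without top edges. We may then assume that $\sigma_k\subseteq S_v$ and that $h_k=\Psi^{m_k}$, with $\Psi\in E_v$ of height $1$. The sequence is admissible for $\phi|_A$, where $A=G_v$. Keep the endpoints lying in the boundary of $A$, and replace each other endpoint $Z$ by the flow point
$$\overline Z=\Psi^{-m_k}(\pi(\Psi^{m_k}Z))\,\langle\Psi\rangle$$
of $A$. By Lemma~\ref{Ldrift}~$(1)$, it differs from the projection of $Z$ to $S_v$ by an element of a drift set, up to a bounded error. So the new geodesics contain all but a bounded part of $\sigma_k$, and the induction hypothesis applies to them. The point $h_k\overline Z$ is at bounded distance from the projection of $h_kZ$ to $S_v$. Since this projection does not increase distances, the conclusion follows.

Suppose now that top edges occur with bounded gaps. If $\cF'$ is sporadic, use the flow points of the element fixing $x_0$ in $S'$. Then $h_k$ moves the locations of all endpoints by an isometry of $S'$. The distance in question is thus at least the number of top edges of $\sigma_k$.

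Finally, let $\cF'$ be nonsporadic. After translating and passing to a subsequence, we claim that $X_k,X'_k\to X$ and $Y_k,Y'_k\to Y$ with $Q_+X\neq Q_+Y$. Under $(a)$, take the ends of the minimal line, which is not a leaf by Lemma~\ref{Lleaves}. Under $(b)$, take two fixed vertices, separated by a top edge, at which the angles tend to infinity. By Lemma~\ref{LQ}~$(1)$, the segments $[Q_+X_k,Q_+X'_k]$ and $[Q_+Y_k,Q_+Y'_k]$ stay a definite distance apart. The dilation factor of $h_k$ tends to infinity, and Lemma~\ref{LQ}~$(2)$ concludes the proof.
\end{proof}

For an oriented segment $\sigma$, let $U^-(\sigma)$ and $U^+(\sigma)$ be the sets of points of $\partial(G,\cF)$ which project to its initial and terminal points. We call $\sigma$ \emph{$\phi$-stable} if, for every $h\in E$, the convex hulls of $hU^-(\sigma)$ and $hU^+(\sigma)$ are disjoint. We denote by $h_\#\sigma$ the segment joining these hulls. It lies in the $h$-image of every geodesic which contains $\sigma$ and has its endpoints in $\partial(G,\cF)$. In particular:
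\begin{equation}\label{Eperiod}
\parbox{0.86\textwidth}{if $\sigma$ is stable and lies on the axis of $\gamma$, and a line $\ell$ contains $\sigma$ and $\gamma^j\sigma$, then $h\ell$ contains $|j|$ periods of the axis of $h(\gamma)$.}
\end{equation}

\begin{coro}\label{Cstable}
\noindent$(1)$ Let $\lambda$ be a minimal line which is not $\phi$-periodic. Every long enough segment of $\lambda$ is $\phi$-stable and has a return whose conjugacy class is not $\phi$-periodic.

\noindent$(2)$ Given $q$ and a finite set of arcs which are not $\phi$-periodic, there is $R$ with the following property. A segment of length at least $R$ is $\phi$-stable if each of its subsegments of length $q$ contains one of these arcs, with angles at least $R$ at both endpoints.
\end{coro}

\begin{proof}
Stability follows from Proposition~\ref{Pstable} by contradiction. The assertion on returns is clear if $\lambda$ is an axis. Otherwise a stable segment $\sigma$ has two noncommuting returns $\gamma_1,\gamma_2$. Suppose that all its returns have periodic classes. For each $m$, choose $h_m$ of height $m$ such that $(h_m)_\#\sigma$ contains one of a fixed finite set of edges. For a return $\gamma$, the axis of $h_m(\gamma)$ contains this edge, so $h_m(\gamma)$ takes finitely many values. Hence any finite set of returns is fixed by some $h_{m'}^{-1}h_m$ with $m\neq m'$.

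The centralizer of $\{\gamma_1,\gamma_2\}$ in $G$ is trivial, so its centralizer in $E$ is cyclic, generated by some $\Theta$. Every return is therefore $\Theta$-periodic. As $G$ has bounded periods, one power of $\Theta$ fixes all returns. It then fixes the ends of $\lambda$, a contradiction.
\end{proof}

\section{Ping-pong on lines}\label{S4}

In this section we prove the following dichotomy.

\begin{theo}\label{Tdicho}
Suppose that $(G,\cF)$ has Kurosh rank at least $2$, and let $\phi,\psi\in\Out(G,\cF)$. There is $N\geq1$ such that $\phi^N,\psi^N$ either freely generate a free group, or preserve the homothety class of a tree $T$ of one of the following kinds:

\noindent$(1)$ a one-edge free splitting in which $\cF$ is elliptic;

\noindent$(2)$ a limit tree of an automorphism which is fully irreducible relative to a nonsporadic system $\cF'\geq\cF$.
\end{theo}

We enlarge $\cF$ to a maximal proper free factor system which is periodic under both $\phi$ and $\psi$, and pass to powers lying in $\Out(G,\cF)$. If $\cF$ is sporadic, then $(1)$ holds. If one of the elements has finite order, the other is fully irreducible and $(2)$ holds. We exclude these cases.

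\subsection{Common periodic objects}

\begin{lem}\label{Lcommon}
No arc, and no simple nonperipheral conjugacy class, is periodic under both $\phi$ and $\psi$. If a minimal line which is not an axis is periodic under both, then $(2)$ holds in Theorem~\ref{Tdicho}.
\end{lem}

\begin{proof}
For a simple class, the smallest free factor system above $\cF$ carrying it would contradict the maximality of $\cF$. In the other cases, let $H$ be generated by powers of $\phi$ and $\psi$ fixing the arc or the class of the line $\lambda$. By maximality, no finite index subgroup of $H$ preserves a larger proper free factor system. By the subgroup theorem of Guirardel and Horbez~\cite[Theorem~1]{GH2}, the group $H$ contains an element $\theta$ which is fully irreducible relative to $\cF$. We apply Theorem~\ref{Ttrees} to $\theta$, and let $\Theta$ be a representative.

If $\theta$ fixed an arc, one of its representatives would fix two distinct points of $T_+$, which is impossible.

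Suppose that $\lambda$ is not a leaf of $T_+$. Take flow points $X,Y$ close to its ends. By Lemma~\ref{LQ}, the geodesics $[\Theta^mX,\Theta^mY]$ share longer and longer segments with $\Theta^m\lambda$, which is equivalent to $\lambda$. So suitable translates of them converge to $\lambda$. The distance between the $Q_-$-images of their endpoints tends to $0$, hence $\lambda$ is a leaf of $T_-$. By Theorem~\ref{Ttrees}~$(3)$, after inverting $\theta$ if necessary, we may thus assume that $\lambda$ is a leaf of $T_-$ and not of $T_+$.

Let $T$ be an $H$-translate of $T_-$. All lines equivalent to $\lambda$ are leaves of $T$, so their images under the Lipschitz map to $T$ have uniformly bounded diameter. Let $\gamma$ be a return taking a very long segment of $\lambda$ into $\lambda$. It is hyperbolic in $T_+$. By Lemma~\ref{LQ}, the lines $\Theta^m\lambda$ and $\Theta^m\gamma^{-1}\lambda$ meet for large $m$. So $\Theta^m(\gamma)$ takes some point of $\Theta^m\lambda$ into $\Theta^m\lambda$, and its translation length in $T$ is bounded. If $T$ were not homothetic to $T_-$, Theorem~\ref{Ttrees}~$(4)$ would show that the ratio of consecutive translation lengths tends to the dilation factor of $\theta$ on $T_+$, which is greater than $1$. Hence $H$ preserves the homothety class of $T_-$.
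\end{proof}

\subsection{Forgetting all but three vertices}

For distinct $u,v,w\in V$, say that $v$ is \emph{$\phi$-between} $u$ and $w$ if it lies on a reduced path from $u$ to $w$ in $\Gamma_\phi$. The next argument is inspired by the use of forgetful maps for pure braids by Leininger and Margalit~\cite{LM}.

\begin{lem}\label{Lcross}
Suppose that $v$ is $\phi$-between $u$ and $w$, and that $w$ is $\psi$-between $u$ and $v$. Then some powers $\phi^N,\psi^N$ freely generate a free group.
\end{lem}

\begin{proof}
Let $Y\subseteq S$ be the finite tree spanned by the elements of $V$ on the two paths. Choose, equivariantly in $x\in V$, characteristic finite index subgroups $G'_x\leq G_x$ which do not identify distinct edges of $Y$ at $x$. Let $K$ be the subgroup generated by all the $G'_x$. It is invariant under $\Aut(G,\cF)$. The quotient $K\backslash S$ is a tree, on which $G/K$ acts with trivial edge stabilizers and vertex stabilizers $G_x/G'_x$. The tree $Y$ embeds in it, so it extends to a lift of $K\backslash S$. The group $K$ is the free product of the $G'_x$ over the vertices of this lift. Killing all $G'_x$ with $x\notin K\{u,v,w\}$ therefore gives a retraction
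$$K\longrightarrow Q=G'_u*G'_v*G'_w.$$

Choose representatives $\Phi,\Psi$ of $\phi^N,\psi^N$ fixing $u$, in the classes adjacent to $u$ on the two paths. Take $N$ so divisible that, for all powers of $\Phi$ and $\Psi$, the elements $g_i$ of~\eqref{Erot} lie in the groups $G'_{y_i}$. Then $\Phi$ and $\Psi$ preserve the $K$-orbits of $u,v,w$, so they induce automorphisms of $Q$. By~\eqref{Erot}, for $m\neq0$, the automorphism induced by $\Phi^m$ preserves $G'_u$ and $G'_v$, and conjugates the subgroup $G'_w$ by a nontrivial element $g\in G'_v$. The same holds for $\Psi^m$ with $v$ and $w$ exchanged.

Write a conjugate of $G'_v$ or $G'_w$ in $Q$ as $qG'_xq^{-1}$, with $q$ reduced and not ending in $G'_x$. List the factors containing the syllables of $q$, followed by $G'_x$. Put the conjugate in $\Omega_v$ or $\Omega_w$ according to the first entry different from $G'_u$. These two disjoint sets are invariant under conjugation by $G'_u$. The automorphism $\Phi^m$ acts on the Bass-Serre tree of the path of groups $G'_u,G'_v,G'_w$. Up to $G'_u$, the geodesic from $u$ to an element of $\Omega_w$ begins with $u,v,w$. Its image begins with $u,v,gw$. So $\Phi^m(\Omega_w)\subseteq\Omega_v$, and similarly $\Psi^m(\Omega_v)\subseteq\Omega_w$. By ping-pong, no nontrivial reduced word in $\Phi,\Psi$ acts on $Q$ as conjugation by an element of $G'_u$.

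Suppose that such a word is conjugation by $g\in G$. Then $g$ fixes $u$ and preserves $Kv$. Its image in $G/K$ fixes two vertices of $K\backslash S$, so $g\in K\cap G_u=G'_u$. This is a contradiction.
\end{proof}

\subsection{Return of windows}

For the rest of the section, we assume that Theorem~\ref{Tdicho} fails for $\phi,\psi$. By Lemma~\ref{Lcommon}, no $\phi$-periodic arc and no line in $\cW(\phi)$ is $\psi$-periodic, and symmetrically. No triple satisfies the hypothesis of Lemma~\ref{Lcross}. It follows that:
\begin{equation}\label{Eescape}
\parbox{0.86\textwidth}{if $x$ is $\psi$-between $u$ and $w$, and $z$ is $\phi$-between $x$ and each of $u,w$, then $z$ is not in the component of $x$ in $\Gamma_\psi$.}
\end{equation}
Indeed, otherwise $x$ would be $\psi$-between $z$ and one of $u,w$.

Given three divisible sequences $(m_{1,k})$, $(m_{2,k})$, $(m_{3,k})$, we write, omitting the index $k$,
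$$h_0=1,\qquad h_1=\psi^{m_1},\qquad h_2=\phi^{m_2}\psi^{m_1},\qquad h_3=\psi^{m_3}\phi^{m_2}\psi^{m_1}.$$
These act on lines up to translation. Put $\cW_1=\cW_3=\cW(\psi)$ and $\cW_2=\cW(\phi)$.

\begin{prop}\label{Preturn}
There is $L_0$ with the following property. Let $\ell_k$ be lines containing a window of size $L_0$ of a type in $\cW(\phi)$, and take any three divisible sequences. Along a subsequence, there is $t\in\{1,2,3\}$ such that $h_t\ell_k$ contains windows of a type in $\cW_t$ with sizes tending to infinity, and $h_s\ell_k$ has angles tending to infinity for $1\leq s<t$.
\end{prop}

\begin{proof}
We begin with an observation. Let $\alpha$ be an arc or a nonperipheral class which is $\psi$-bounded but not $\psi$-periodic. Then $h_1\alpha$ is broken into its $\psi$-pieces, none of which is $\phi$-periodic. If one piece is $\phi$-unbounded, the length of $h_2\alpha$ tends to infinity by Lemma~\ref{Lexpand}. Otherwise this length is bounded in terms of $\alpha$ alone.

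In the latter case, \emph{along a subsequence, $h_2\alpha$ is broken, and the interior vertices of the $\phi$-paths of all the $\psi$-pieces give junctions}. To see this, subdivide the image of each $\psi$-piece at these vertices. There is at least one in each piece, and the angles there tend to infinity. An old junction is thus surrounded by two new ones. They are distinct, since they were distinct before applying $\phi^{m_2}$, when the angle at the old junction was large. If the angle at the old junction still tends to infinity, we keep it. Otherwise, along a subsequence, its two neighbors form a fixed arc and we omit it. This changes the angles at the neighbors by a bounded amount.

It is enough to find $L_0$ for each type. In each case we show that $h_t\ell_k$ contains $h_t\alpha$, or a period of it, for some $\alpha$ such that the length of $h_{t-1}\alpha$ is bounded and that of $h_t\alpha$ tends to infinity. Corollary~\ref{Ccreate} then provides the windows. The large angles at earlier times come from the junctions.

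\medskip\noindent{\bf Case 1.} The type is a sequence of arcs $(\alpha_i)_{i\in\ZZ/s\ZZ}$.

Let $t=1$ if some $\alpha_i$ is $\psi$-unbounded. Otherwise let $t=2$ if some $\psi$-piece of some $\alpha_i$ is $\phi$-unbounded, and $t=3$ if none is.

Suppose that $t=3$, and write $\alpha_0=(u,w)$. Let $x$ be the next element of $V$ on the $\psi$-path from $u$ to $w$, and $z$ the next one on the $\phi$-path from $u$ to $x$. Then $x\neq w$ and $z\neq x$. Since $x$ is $\psi$-between $u$ and $w$, Lemma~\ref{Lcross} shows that neither of $u,w$ is $\phi$-between $x$ and the other. So the $\phi$-path from $u$ to $x$ starts with the common neighbor of $u$ and $w$, and $z\neq w$. By~\eqref{Eescape}, the arc $(u,z)$ is $\psi$-unbounded. It is the first piece of $h_2\alpha_0$.

By Lemma~\ref{Lexpand}, for each of the three values of $t$, the length of some $h_t\alpha_i$ tends to infinity. For $j<t$, the arcs $h_j\alpha_i$ have uniformly bounded length. Moreover, the first piece of $h_j\alpha_0$ is a fixed arc which is not periodic under the next generator: it is $\alpha_0$, $(u,x)$ or $(u,z)$. By Corollary~\ref{Cstable}~$(2)$, there is $R$, independent of the sequences, with the following property for large $k$. A chain for $(h_j\alpha_i)$ of length $R$ with angles at least $R$ spans a segment which is stable for the next generator.

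Suppose that $h_j\ell_k$ passes through such a chain of length $L$, with angles at least $R$. Apply the next power. The image is a chain for $(h_{j+1}\alpha_i)$. Since triples with congruent indices lie in distinct orbits, at most $C$ of them have angle less than $R$, where $C$ depends only on $R$ and $s$. So there is a subchain of length at least $L/(C+1)-2$ with all angles at least $R$, whose vertices lie in order on a geodesic. By stability, $h_{j+1}\ell_k$ meets both the segment spanned by its first $R$ arcs and the one spanned by its last $R$ arcs. It thus contains everything in between. If $L_0$ is large, $t$ repetitions of this step show that $h_t\ell_k$ contains every $h_t\alpha_i$.

\medskip\noindent{\bf Case 2.} The type is the axis of an element $a$.

Define $t$ as in Case~1, using $\alpha=[a]$. Suppose that $t=3$. The elements $x_i\in V$ on the $\psi$-path of $a$ then lie in one component of $\Gamma_\phi$, which $a$ preserves. As $[a]$ is $\phi$-periodic, $a$ fixes a class $o$ in this component. Choose $x=x_i$ at maximal distance from $o$, and let $[\Phi]$ be its neighbor in the direction of $o$. Neither of $x_{i\pm1}$ is adjacent to $[\Phi]$, since $\psi$-pieces are not $\phi$-periodic. By maximality, $[\Phi]\neq o$, and the next vertex $z$ in the direction of $o$ is $\phi$-between $x$ and each of $x_{i\pm1}$. By~\eqref{Eescape}, the arc $(x,z)$ is $\psi$-unbounded.

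We check that the junction at $x$ survives in $h_2\alpha$. In $h_1\alpha$ it has the form $(x_{i-1},x,\theta_kx_{i+1})$, where $\theta_k\in G_x-\{1\}$ tends to $1$ in the profinite topology. In $h_2\alpha$ it becomes $(z,x,\theta'_kz)$, where $\theta'_k$ is the image of $\theta_k$ under an automorphism of $G_x$. So $\theta'_k$ is nontrivial and tends to $1$ in the profinite topology. By residual finiteness it leaves every finite set. Hence $(x,z)$ is a piece of $h_2\alpha$.

For each value of $t$, the length of $h_t\alpha$ thus tends to infinity. By Corollary~\ref{Cstable}, there is $R$ independent of the sequences such that, for $j<t$ and large $k$, any $R$ periods of $h_j\alpha$ form a segment which is stable for the next generator. By~\eqref{Eperiod}, if $\ell_k$ contains $3R+3$ periods of $a$, then $h_j\ell_k$ contains a period of $h_j\alpha$ for all $j\leq t$.

\medskip\noindent{\bf Case 3.} The type is a line $\lambda$ of kind (E).

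By Corollary~\ref{Cstable}~$(1)$, choose a $\psi$-stable segment $\sigma_0\subseteq\lambda$ with a return $\gamma_0$ whose class is not $\psi$-periodic. If some return of $\sigma_0$ is $\psi$-unbounded, then~\eqref{Eperiod} gives the conclusion with $t=1$, for $L_0$ large. Assume that all of them are $\psi$-bounded.

The returns between consecutive occurrences of $\sigma_0$ have bounded length. We claim that their $\psi$-iterates have uniformly bounded length. If not, some broken sequence of these returns has iterates of unbounded length. One of its pieces is then $\psi$-unbounded. By Lemma~\ref{Lexpand}, the iterates of its late terms have lengths which are at least comparable to those of this piece, as the proof of that lemma applies to every large exponent once $k$ is large. So these terms are $\psi$-unbounded, a contradiction.

Let $\sigma_1$ be the convex hull of $\sigma_0\cup\gamma_1\sigma_0$, where the return $\gamma_1$ is so long that $\sigma_1$ contains two disjoint translates of the hull of $\sigma_0\cup\gamma_0\sigma_0$. By stability, each of them yields a large angle on the axis of $h_1(\gamma_1)$. So $h_1[\gamma_1]$ is broken, with at least two junctions in each period. Hence $(h_1)_\#\sigma_1$ contains a $\psi$-piece of $[\gamma_1]$, with angles tending to infinity at both ends.

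Translates of $\sigma_1$ occur in $\lambda$ with bounded gaps. By the claim, the corresponding pieces occur with uniformly bounded gaps in the image. By Corollary~\ref{Cstable}~$(2)$, there is a segment $\sigma_2\subseteq\lambda$, independent of the sequences, such that $(h_1)_\#\sigma_2$ contains a $\phi$-stable segment for large $k$. Enlarge it so that it contains $\sigma_1$ and has a $\phi$-unbounded return $\gamma$. For $L_0$ large, $\ell_k$ contains a translate of $\sigma_2\cup\gamma\sigma_2$. By~\eqref{Eperiod}, the line $h_2\ell_k$ then contains a period of $h_2[\gamma]$.

The class $[\gamma]$ is $\psi$-bounded, and it is not $\psi$-periodic because its images have large angles. If all its $\psi$-pieces were $\phi$-bounded, then $\gamma$ would preserve a component of $\Gamma_\phi$, contradicting Lemma~\ref{Lbounded}. So the length of $h_2[\gamma]$ tends to infinity, and we take $t=2$.
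\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tdicho}]
Suppose first that $\cW(\phi)$ and $\cW(\psi)$ are empty. By Corollary~\ref{Ccreate}, all arcs and classes are bounded for both elements. If $\cF=\varnothing$, a primitive class is periodic under both, which contradicts Lemma~\ref{Lcommon}. Otherwise there is a $\phi$-periodic arc. The argument for $t=3$ in Case~1 then produces a $\psi$-unbounded arc, a contradiction.

So we may assume that $\cW(\phi)\neq\varnothing$. Take $L_0$ satisfying Proposition~\ref{Preturn} for both $(\phi,\psi)$ and $(\psi,\phi)$. Choose an axis $\ell$ which contains a window of size $L_0$ of a type in $\cW(\phi)$ and is not equivalent to any line in the two lists. There is $L\geq L_0$ such that $\ell$ has no angle at least $L$ and no window of size $L$ of any listed type.

By Proposition~\ref{Preturn}, there is $N$ with the following property. Start from a line with a window of size $L_0$ for one generator. Apply alternately nonzero powers of $\phi^N$ and $\psi^N$, beginning with the other generator. Within three steps one obtains a window of size $L$ for the generator just applied, and the intermediate lines have an angle at least $L$. By induction, every later line has a window of size $L$ or an angle at least $L$.

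By assumption there is a relation between $\phi^N$ and $\psi^N$. Both have infinite order, so we may take it to be cyclically alternating, with a power of $\psi^N$ applied first. It takes $\ell$ to a translate of $\ell$, which contradicts the choice of $L$.
\end{proof}

\section{The power alternative}\label{S5}

The power alternative passes to subgroups, finite index overgroups and finite direct products. It passes in both directions through surjections with finite kernel. If a group satisfies it and contains the image of $\langle a,b\rangle$ under a homomorphism, then either powers of $a,b$ freely generate a free group, or the images of some powers commute. We use these facts without further comment.

\subsection{Groups preserving a tree}

Let $T$ be a tree as in Theorem~\ref{Tdicho}. It has trivial segment stabilizers and finitely many orbits of directions at branch points. Each point stabilizer $A$ is cyclic or is a free factor of smaller Kurosh rank. In this subsection we assume that all the groups $A\rtimes\Aut(A,\cF|_A)$ satisfy the power alternative.

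Let $H\leq\Out(G,\cF)$ preserve the homothety class of $T$ and each orbit of directions at branch points. For a direction $d$ at a branch point $x$, each $h\in H$ has a unique representative $h_d$ fixing $d$, because $G$ acts freely on directions. The map $h\mapsto h_d$ is a homomorphism, and $h_d$ preserves $G_x$. We identify $G$ with its group of inner automorphisms.

\begin{lem}\label{Lout}
Any two elements $\phi,\psi\in H$ have powers which commute or freely generate a free group.
\end{lem}

\begin{proof}
For directions $d,d'$ at $x$, the map $h\mapsto(h_{d'}h_d^{-1},h_d|_{G_x})$ is a homomorphism to $G_x\rtimes\Aut(G_x,\cF|_{G_x})$. Let $x$ range over representatives of the orbits of branch points, and $d,d'$ over representatives of the $G_x$-orbits of directions at $x$. After passing to powers, we may assume that these finitely many homomorphisms kill $\kappa=[\phi,\psi]$. Then $\kappa_d=\kappa_{d'}$, and $\kappa_d$ centralizes $G_x$. So, for every direction $d$ at a branch point, $\kappa_d$ fixes all directions at that point.

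The map $\kappa_d$ is an isometry, so it fixes a nondegenerate closed subtree. If this subtree were not $T$, it would contain a point with a fixed direction $d'$ and a direction which is not fixed. This would be a branch point with $\kappa_d=\kappa_{d'}$, a contradiction. Hence $\kappa_d$ acts trivially on $T$, and $\kappa=1$.
\end{proof}

\begin{lem}\label{Laut}
Let $a,b\in\Aut(G,\cF)$ represent commuting elements of $H$. Then $a,b$ have powers which commute or freely generate a free group.
\end{lem}

\begin{proof}
Replace $a$ by a power fixing all $a$-periodic elements. Let $d$ be a direction at a fixed branch point of $a$, with $a^kd=d$ for some $k\geq1$. Write $ad=gd$ with $g\in G$. Then $(g^{-1}a)^k=a^k$, as both fix $d$ and have the same outer class. So $g$ commutes with $a^k$, hence with $a$. Thus $g^k=1$, and $g=1$. After squaring $a$ to deal with points of valence $2$, every periodic direction at a fixed point of $a$ is fixed. We do the same for $b$.

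Let $\widehat T=\overline T\cup\partial_\infty T$, which is compact and Hausdorff for the observers' topology~\cite{CHL}. We claim that every $y\in\widehat T-\Fix(a)$ has a neighborhood whose images under $a^m$ converge to a fixed point as $m\to+\infty$, and also as $m\to-\infty$. This is clear for a hyperbolic isometry. Otherwise let $x$ be the projection of $y$ to the fixed set of $a$ in $\overline T$. If the direction at $x$ containing $y$ is not fixed, its images are pairwise distinct and converge to $x$. If it is fixed, then $a$ is not an isometry, and the direction contains an invariant ray starting at $x$. The point $y$ projects to an interior point of this ray. The images of the set of points projecting to a small interval around it converge to $x$ in one direction of time, and to the end of the ray in the other.

By compactness, high powers of $a$ take the complement of any open neighborhood of $\Fix(a)$ into that neighborhood. If $\Fix(a)$ and $\Fix(b)$ are disjoint in $\widehat T$, ping-pong applies. Otherwise let $x$ be a common fixed point. The commutator subgroup of $\langle a,b\rangle$ lies in $G_x$, so we may assume that $G_x\neq1$. If $x$ is an end, then $G_x$ is cyclic and $a,b$ act by translations on its axis. Their commutator fixes this axis, so it is trivial. Otherwise $x$ is a branch point. Choose a direction $d$ at $x$, and send $\Phi\in\langle a,b\rangle$, with outer class $h$, to $(\Phi h_d^{-1},h_d|_{G_x})$. This homomorphism to $G_x\rtimes\Aut(G_x,\cF|_{G_x})$ is injective on the commutator subgroup, and the lemma follows.
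\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We prove by induction on the Kurosh rank that $\Out(G,\cF)$ and $G\rtimes\Aut(G,\cF)$ satisfy the power alternative. The hypotheses on $G$ pass to free factors. In rank at most $1$, the statement is assumed or obvious. In higher rank, Theorem~\ref{Tdicho} and Lemma~\ref{Lout} give it for $\Out(G,\cF)$.

Let $a,b\in\Aut(G,\cF)$. If powers of their outer classes freely generate a free group, we are done. Otherwise, after passing to powers, these classes commute and preserve a tree as in Theorem~\ref{Tdicho}. Lemma~\ref{Laut} then applies. Finally, $G$ has trivial center, so $(g,\Phi)\mapsto(g\Phi,\Phi)$ embeds $G\rtimes\Aut(G,\cF)$ in $\Aut(G,\cF)^2$.
\end{proof}

\subsection{Hyperbolic groups}

\begin{lem}\label{Loneended}
If $A$ is a one-ended torsion-free hyperbolic group, then $\Out(A)$ and $\Aut(A)$ satisfy the power alternative.
\end{lem}

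\begin{proof}
Mapping class groups of compact surfaces, possibly with marked points, satisfy the power alternative by~\cite{McC} and the usual passage to closed orientable surfaces (see also~\cite{Kob}). This covers surface groups. In general, by Levitt~\cite{Lev}, a finite index subgroup of $\Out(A)$ is the quotient by a central subgroup of a product of a free abelian group and mapping class groups of surfaces with boundary. The power alternative passes to such a quotient, since a nonabelian free subgroup meets the center trivially.

Let $a,b\in\Aut(A)$ have infinite order. We may assume that their outer classes commute. They act on Bowditch's canonical JSJ tree~\cite{Bow}, on which $A$ acts acylindrically. Associate to each of them its axis if it is hyperbolic, and its set of periodic points otherwise. By the ping-pong lemmas of~\cite[Section~3.2]{HMS}, powers of $a,b$ freely generate a free group in two cases: when these sets are disjoint, and when one is an axis and their intersection is bounded. If one is an axis and the intersection is unbounded, a commutator of powers fixes a segment longer than the acylindricity constant. It lies in $A$, so it is trivial.

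In the remaining case, powers of $a$ and $b$ fix a vertex $v$. Vertices with cyclic stabilizer have finite valence, so we may assume that $A_v$ is not cyclic. Commutators of these powers lie in $A_v$, which has trivial center. It is therefore enough to consider their restrictions to $A_v$. If $v$ is a surface vertex, then $A_v$ is free and Theorem~\ref{T2} applies. If $v$ is rigid, powers of the restrictions are inner~\cite{Lev}, and the power alternative in the hyperbolic group $A$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We may assume that $G$ is nonelementary. Being residually finite, it has a torsion-free characteristic subgroup $G_0$ of finite index. The map $\Aut(G)\to\Aut(G_0)$ has finite kernel. So do the maps from $\Aut(G)/G_0$ to $\Out(G)$ and to $\Out(G_0)$. We may thus assume that $G$ is torsion-free. Take its Grushko decomposition. The factors $A_i$ are one-ended and hyperbolic, with trivial center, so $A_i\rtimes\Aut(A_i)$ embeds in $\Aut(A_i)^2$. The groups $\Aut(G,\cF)$ and $\Out(G,\cF)$ have finite index in $\Aut(G)$ and $\Out(G)$. The result follows from Lemma~\ref{Loneended} and Theorem~\ref{T2}.
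\end{proof}

\section{Products of high powers in $\Out(F_n)$}\label{S6}

In this section $G=F_n$ and $\cF=\varnothing$, and $S$ is a Cayley tree.

\begin{proof}[Proof of Theorem~\ref{T3}]
The stabilizer of the homothety class of a limit tree of a fully irreducible element is virtually cyclic~\cite{BFH}. By the hypotheses and Lemma~\ref{Lcommon}, no minimal line is periodic under both $\phi$ and $\psi$.

Call a segment $\sigma$ \emph{$\phi$-expanding} if it is $\phi$-stable and the length of $(\phi^m)_\#\sigma$ tends to infinity with $|m|$. By Corollary~\ref{Cstable}~$(1)$, a minimal line which is not $\phi$-periodic contains such a segment: take the hull of a stable segment and its image under a nonperiodic return. As $S$ is locally finite, the closure of the orbit of any line contains a minimal line. By compactness, there are $R$ and finitely many segments, each expanding for $\phi$ or for $\psi$, such that every segment of length $R$ contains a translate of one of them.

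Let $\sigma,\sigma'$ be stable segments with no common edge, lying in this order on a line. Then $U^+(\sigma)\cap U^-(\sigma')\neq\varnothing$. A common edge of $h_\#\sigma$ and $h_\#\sigma'$ would separate $hU^+(\sigma)$ from $hU^-(\sigma')$. So there is no such edge.

Let $A$ be a nontrivial cyclic subgroup or a nontrivial proper free factor, and let $|A|$ be the number of edges of its core graph. Cutting this graph at its branch points, or at one vertex if it is a circle, gives at most $3n$ paths. They contain at least $|A|/R-3n$ of our expanding segments, with no common edges. Any two lifts of these segments to the minimal subtree of $A$ lie on a common line of this subtree. By the previous paragraph, their contributions to the core graph of an image of $A$ add up. Hence, for large $|m|$ and $|m'|$,
$$|\phi^m(A)|+|\psi^{m'}(A)|\geq6R\,(|A|/R-3n).$$
The right-hand side exceeds $2|A|$ when $|A|\geq5nR$. There are finitely many conjugacy classes with $|A|<5nR$, and each has an infinite orbit under $\phi$ or under $\psi$. So there is $N_0$ such that
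\begin{equation}\label{Eflare}
\max\{|\phi^m(A)|,\,|\psi^{m'}(A)|\}>|A|\qquad\text{for all $A$ and all $|m|,|m'|\geq N_0$.}
\end{equation}

Let $N\geq N_0$, and consider a cyclically alternating word in nonzero powers of $\phi^N$ and $\psi^N$. Suppose that a power of it fixes the conjugacy class of some $A$. Applying the syllables one at a time gives a cycle of conjugacy classes. One with the largest core graph contradicts~\eqref{Eflare}. So the word represents a fully irreducible atoroidal element, which in particular is nontrivial. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $a_1,a_2,a_3$ be a basis of $F_3$. For $i\neq j$, consider the automorphism which conjugates $a_i$ by $a_j$ and fixes the other two letters. Let $x_{ij}$ be its $N$-th power. For $\{i,j,k\}=\{1,2,3\}$, the elements $x_{ij}$ and $x_{kj}$ commute, and their product $y_j$ is conjugation by $a_j^N$. Moreover, $x_{kj}$ fixes $a_i$, so it commutes with $y_i$.

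Suppose that the group generated by the $x_{ij}$ embeds in a right-angled Artin group. We use the centralizer theorem of Servatius~\cite{Ser}. Every element is a product of nonzero powers of its \emph{pure factors}, which commute pairwise and are defined up to inversion. If two elements commute, then so do their pure factors, and each pure factor of their product is a pure factor of one of them.

Let $P_j$ be the set of pure factors of $y_j$. Let $P_{ji}\subseteq P_j$ consist of those which are not pure factors of $x_{kj}$. Since $y_j=x_{ij}x_{kj}$, the sets $P_{ji}$ and $P_{jk}$ are disjoint. Since $x_{kj}$ commutes with $y_i$, every element of $P_j-P_{ji}$ commutes with all of $P_i$. Hence $[y_1,y_2]$ lies in the group generated by $P_{12}\cup P_{21}$. This group centralizes $P_3$, because $P_{12}\subseteq P_1-P_{13}$ and $P_{21}\subseteq P_2-P_{23}$. So $[[y_1,y_2],y_3]=1$. This is absurd, as $y_1,y_2,y_3$ freely generate a free group. Finally, $\Aut(F_3)$ embeds in $\Out(F_n)$ for $n\geq4$.
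\end{proof}

\end{document}
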